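\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb,hyperref}
\usepackage[margin=2.5cm]{geometry}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\W}{\mathbb W}
\newcommand{\E}{\mathbb E}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cC}{\mathcal C}
\newcommand{\cR}{\mathcal R}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\pp}{\overline\partial}
\newcommand{\ddb}{\sqrt{-1}\,\partial\overline\partial}
\newcommand{\DHm}{\mathrm{DH}}
\newcommand{\hvol}{\widehat{\operatorname{vol}}}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Fut}{Fut}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
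\DeclareMathOperator{\Lie}{Lie}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}
\title{K-polystability and boundedness of singular K\"ahler--Ricci shrinkers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the polarized Fano fibration underlying a singular K\"ahler--Ricci shrinker is K-polystable, and that in each dimension the shrinkers with entropy bounded below lie in finitely many algebraic families. This covers all shrinkers obtained as noncollapsed limits of K\"ahler--Ricci flows. Along the way we prove the boundedness conjecture of Sun and Zhang for K-semistable polarized Fano fibrations. As applications, Gaussian densities of K\"ahler--Ricci flow singularities can accumulate only at zero, and complete K\"ahler--Ricci shrinkers have finitely many diffeomorphism types in each dimension.
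\end{abstract}
\maketitle

\section{Introduction}

Singularities of the K\"ahler--Ricci flow are modeled on shrinking gradient K\"ahler--Ricci solitons, or shrinkers, which need be neither compact nor smooth. Once these models are known to be algebraic varieties, one asks which varieties occur and whether they fit into finitely many families. For K\"ahler--Einstein Fano varieties, the basic results in this direction are K-polystability \cite{Ber16} and boundedness under a lower volume bound \cite{Jia20}. In this paper we prove both for singular shrinkers.

Sun--Zhang \cite{SZ24} showed that a complete smooth shrinker is a polarized Fano fibration, and proposed a theory of K-stability and moduli for such fibrations. Hallgren--Zhang \cite{HZ26} obtained the fibration for singular shrinkers arising in either of two settings:
\begin{enumerate}
\item[(I)] noncollapsed $\mathbb F$-limits of compact K\"ahler--Ricci flows, including all tangent flows at finite-time singularities;
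\item[(II)] pointed Gromov--Hausdorff limits of complete K\"ahler--Ricci shrinkers with entropy bounded below.
\end{enumerate}
Their theorem does not address stability, and the bounds in its proof depend on the individual shrinker.

More is known in the smooth case. K-polystability was proved by Cifarelli--Esparza \cite{CE25} for asymptotically conical shrinkers and by Esparza--Zhang \cite{EZ26} for all complete noncompact ones. The entropy \cite{Zha26}, the critical values of the potential \cite{EZ26} and the scalar curvature \cite{LZ26} satisfy dimensional bounds; see \cite{GPSS22} for compact shrinkers. To our knowledge, boundedness of the underlying varieties was open even for smooth noncompact shrinkers.

Our main result strengthens \cite[Theorem A]{HZ26} as follows. Boundedness is meant in the sense of Definition \ref{def:bounded}, which allows only finitely many soliton vector fields.

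\begin{mainthm}\label{A}
Let $X$ be a singular K\"ahler--Ricci shrinker of complex dimension $n$ arising in setting (I) or (II).
\begin{enumerate}
\item The polarized Fano fibration of $X$ is K-polystable.
\item For each $\Lambda$, those $X$ with entropy $W\ge-\Lambda$ form a bounded family of polarized Fano fibrations. They have finitely many entropies and homeomorphism types, their Cartier indices are bounded, and the values of their potentials at the zeros of the soliton vector field form a finite set.
\end{enumerate}
\end{mainthm}

Conversely, the entropy is bounded below on any bounded family, so the hypothesis in (2) is necessary. Theorem \ref{A} follows from \cite{HZ26} and two results which make no reference to limits. The first is analytic.

\begin{mainthm}\label{B}
Let $(\pi\colon X\to Y,\xi)$ be a polarized Fano fibration carrying a singular K\"ahler--Ricci shrinker (Definition \ref{def:shrinker}) of entropy $W$. Then it is K-polystable, and its weighted volume is $e^{n+W}$.
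\end{mainthm}

For compact $X$ this is due to Berman--Witt Nystr\"om \cite{BWN14}, and for smooth complete $X$ to \cite{EZ26}. The proof in \cite{EZ26} rests on growth estimates for the metric, obtained from heat kernel bounds and the maximum principle. We use no such estimates, nor completeness. As in \cite{Ber16}, we apply Berndtsson's convexity theorem \cite{Bern09} along a ray of metrics. The equality case is treated differently. In place of the rigidity theorem of \cite{Bern15}, we take a second variation at the initial point of the ray, where the metric is smooth and positive. This produces a holomorphic vector field, and a comparison of traces shows that it generates the test configuration.

The second result is algebraic. It is the boundedness conjecture stated after \cite[Conjecture 6.7]{SZ24}; see also \cite[Conjecture 3.4]{Oda25}.

\begin{mainthm}\label{C}
For every $n$ and $\epsilon>0$, the $n$-dimensional K-semistable polarized Fano fibrations with weighted volume at least $\epsilon$ form a bounded family. Their weighted volumes form a finite set.
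\end{mainthm}

When $Y$ is a point and $\xi=0$, this is Jiang's theorem \cite{Jia20}. When $X=Y$, it corresponds to the theorem of Xu--Zhuang \cite{XZ24} on Fano cones. Our proof uses the general form of their theorem, applied to the anticanonical cone over $X$. That cone need not be K-semistable, and the point is to bound its local volume from below by the weighted volume. Han--Qi--Zhuang \cite{HQZ25} derived related boundedness results for Fano fibration germs from \cite{XZ24}, in terms of a different volume. The relative cone also appears in \cite{HMQWZ26}.

We obtain the following applications.

\begin{mainthm}\label{D}
Fix $n$.
\begin{enumerate}
\item The Gaussian densities $e^W$ of tangent flows of compact $n$-dimensional K\"ahler--Ricci flows have no accumulation point other than $0$. For a given flow, the tangent flows at all points of the singular time lie in one bounded family.
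\item The complete smooth $n$-dimensional K\"ahler--Ricci shrinkers form a bounded family. They have finitely many diffeomorphism types and finitely many entropies.
\end{enumerate}
\end{mainthm}

We do not prove the converse of Theorem \ref{B}, which is the existence part of the Yau--Tian--Donaldson conjecture of \cite{SZ24}. We also do not prove uniqueness of the singular metric.

\subsection*{Outline of Paper}
Section \ref{s:prelim} contains the definitions and the results we quote. In Section \ref{s:bergman} we determine the asymptotics of the Bergman kernels of a singular shrinker. Theorem \ref{B} is proved in Section \ref{s:poly}. In Section \ref{s:bdd} we prove Theorem \ref{C} and deduce Theorems \ref{A} and \ref{D}.

\subsection*{Conventions and Notation}
\begin{itemize}
\item Shrinkers satisfy $\Ric(\omega)+\ddb f=\omega$, and $\xi=J\nabla f$. We write $\Delta=g^{i\bar j}\partial_i\partial_{\bar j}$.
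\item A volume form is identified with a metric $e^{-\varphi}$ on $-K_X$. We abbreviate plurisubharmonic to psh.
\item $A_X$ denotes the log discrepancy. Integrals are taken over $X^{\reg}$.
\item A basis is \emph{adapted} to a filtration if each step of the filtration is spanned by basis vectors. Any two filtrations of a finite-dimensional space have a common adapted basis.
\end{itemize}

\section{Preliminaries}\label{s:prelim}

\subsection{Polarized Fano fibrations}
A \emph{polarized Fano fibration} $(\pi\colon X\to Y,\xi)$ consists of the following data \cite{SZ24}. The map $\pi$ is a projective morphism from an $n$-dimensional klt variety onto a normal affine variety, with $\pi_*\cO_X=\cO_Y$ and $-K_X$ ample. The vector field $\xi$ generates a dense subgroup of a compact torus $\T$ acting algebraically on $X$, and it has positive weight on every nonconstant eigenfunction in $\cO(Y)$. The vectors in $\Lie\T$ with this positivity property form the open \emph{Reeb cone}.

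Let $o\in Y$ be the fixed point and $\gamma_\tau$ the flow of $-\frac12J\xi$. Then $\pi(\gamma_\tau x)\to o$ locally uniformly as $\tau\to-\infty$. The ring
\[
R=\bigoplus_{m\ge0}R_m,\qquad R_m=H^0(X,\cO_X(-mK_X))=\bigoplus_\lambda R_{m,\lambda},
\]
is a finitely generated normal domain. Here $\gamma_\tau^*s=e^{\lambda\tau/2}s$ for $s\in R_{m,\lambda}$. The $R_{m,\lambda}$ are the $\T$-weight spaces; they are finite-dimensional, and $R_{0,0}=\C$. Their nonzero elements are called \emph{homogeneous}. Every holomorphic section of $-mK_X$ over $X^{\reg}$ of weight $\lambda$ lies in $R_{m,\lambda}$, by normality, relative GAGA and Taylor expansion at $o$.

Fix $r$ with $rK_X$ Cartier, and $b>0$ such that $\lambda+bm>0$ for all nonconstant homogeneous elements. Put $R_{m,\le c}=\bigoplus_{\lambda\le cm}R_{m,\lambda}$, and let $(s_i)$ be a homogeneous basis of $R_m$ with weights $\lambda_i$. It is standard \cite{LM09,SZ24} that, for $m\geq 1$,
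\begin{equation}\label{e:DH}
\dim R_{m,\le c}\le Cm^n(1+|c|)^n,\qquad m^{-n}\sum_i\delta_{\lambda_i/m}\longrightarrow\DHm
\end{equation}
for a nonzero measure $\DHm$ on $[-b,\infty)$. The \emph{weighted volume} is
\[
\W=\W(\xi)=\lim_{m\to\infty}m^{-n}\sum_ie^{-\lambda_i/m}=\int e^{-\lambda}\,d\DHm.
\]
If a compact torus $\T'\supset\T$ acts effectively on $X$, the same formula defines a smooth strictly convex function $\W$ on its Reeb cone. This function depends only on the multiplicities of the $\T'$-weights in the $R_m$.

\begin{definition}\label{def:bounded}
A set of polarized Fano fibrations is \emph{bounded} if there are finitely many families $\cX_j\to\cY_j\to B_j$ of finite type, flat over $B_j$, each with a fiberwise torus action and a fixed vector $\xi_j$ in the Lie algebra of that torus, such that every member of the set is isomorphic to a fiber of some family polarized by $\xi_j$.
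\end{definition}

\subsection{K-stability}
A \emph{special test configuration} is a $\T\times\C^*$-equivariant Fano fibration $\cX\to\cY$, flat over $\C$, which is a product over $\C^*$ and whose central fiber $(X_0\to Y_0,\xi)$ is a polarized Fano fibration \cite[Section 5]{SZ24}. For $s\in R_m$ with $m$ sufficiently divisible, let $p(s)$ be the order along $X_0$ of the invariant extension of $s$, viewed as a rational section of $-mK_{\cX/\C}$. Then $\cX$ is the Proj of the Rees algebra of $p$, and $X_0$ is the Proj of its associated graded ring.

The Futaki invariant is the derivative of the weighted volume of $X_0$ along the $\C^*$-action. In terms of homogeneous bases adapted to $p$,
\begin{equation}\label{e:Fut}
\Fut(\cX)=-\lim_{m\to\infty}m^{-n-1}\sum_ip(s_i)e^{-\lambda_i/m}.
\end{equation}
The fibration is \emph{K-semistable} if $\Fut\ge0$ for all special test configurations. It is \emph{K-polystable} if, in addition, equality holds only for products. The product configuration of an integral $\eta\in\Lie\T'$ has $\Fut=D_\eta\W(\xi)$. So K-semistability implies that $\xi$ is a critical point of $\W$ for every $\T'$. In particular it implies
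\begin{equation}\label{e:bary}
\int\lambda e^{-\lambda}\,d\DHm=0 .
\end{equation}

Let $v$ be the order of vanishing along a $\T$-invariant prime divisor over $X$, or along a $\T\times\C^*$-invariant prime divisor over the vertex of $\Spec R$. Izumi's inequality gives $C_0>0$ with
\begin{equation}\label{e:izumi}
0\le v(s)\le C_0(\lambda+bm)\qquad(s\in R_{m,\lambda}\setminus\{0\}).
\end{equation}
Using homogeneous bases adapted to $v$, set
\[
S(v)=\W^{-1}\lim_{m\to\infty}m^{-n-1}\sum_iv(s_i)e^{-\lambda_i/m}.
\]
The limit exists by \cite{BC11}, the tails being controlled by \eqref{e:DH} and \eqref{e:izumi}.

\begin{lemma}\label{l:tc}
Let $\cX$ be a special test configuration with $p\ge0$ on $R_0$. Then either $p\equiv0$, or there are a $\T$-invariant prime divisor $E$ over $X$ and $q>0$ such that
\[
p(s)=q\big(\ord_E(s)-mA_X(E)\big),\qquad\Fut(\cX)=q\W\big(A_X(E)-S(\ord_E)\big).
\]
The condition $p\ge0$ on $R_0$ can always be arranged by twisting the $\C^*$-action by an integral Reeb vector $\eta$. Twisting adds $D_\eta\W(\xi)$ to $\Fut$ and does not affect whether $\cX$ is a product.
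\end{lemma}

\begin{proof}
The valuation $\ord_{X_0}$ is the Gauss extension of its restriction $w$ to $\C(X)$, and $w$ is trivial or divisorial \cite[Section 4]{BHJ17}. Since $w=p\ge0$ on $R_0$, it has a center on $Y$, and hence on $X$. Then $X_0$ has log discrepancy $A_X(w)+1$ over $X\times\C$. This gives $p(s)=w(s)-mA_X(w)$, and \eqref{e:Fut} gives the second formula. Twisting adds the $\eta$-weight of $s$ to $p(s)$. For a large multiple of $\eta$, this makes $p$ nonnegative on a finite set of homogeneous generators of $R_0$.
\end{proof}

\subsection{Singular K\"ahler--Ricci shrinkers}
\begin{definition}\label{def:shrinker}
A \emph{singular K\"ahler--Ricci shrinker} on $(\pi\colon X\to Y,\xi)$ is a $\T$-invariant pair $(\omega,f)$ such that:
\begin{enumerate}
\item $\omega$ is a closed positive current with locally bounded potentials, and is a smooth K\"ahler form on $X^{\reg}$;
\item $f$ is continuous, proper and bounded below on $X$, and smooth on $X^{\reg}$;
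\item $\Ric(\omega)+\ddb f=\omega$ and $\xi=J\nabla f$ on $X^{\reg}$.
\end{enumerate}
\end{definition}

This is the definition of Sun--Zhang recalled in \cite[Definition 2.7]{XuZh26}, without its integrability condition. It includes complete smooth shrinkers by \cite{SZ24}. It includes those of settings (I) and (II) by \cite[Theorems A and B]{HZ26}.

By (3), the function $u=|\nabla^{1,0}f|^2-\Delta f$ differs from $f$ by a constant. Put
\begin{equation}\label{e:nu}
\nu=e^{-u}\frac{\omega^n}{(2\pi)^nn!}=e^{-\varphi}.
\end{equation}
The metric $e^{-\varphi}$ on $-K_X$ has curvature $\omega$. Its weights are locally bounded on $X$, since pluriharmonic functions extend across the singular set. Moreover $\mathcal L_{\nabla f/2}\,\nu=-u\nu$.

We define the entropy $W$ by $\nu(X)=e^{n+W}$. With the normalization $(2\pi)^{-n}\int e^{-f}\omega^n/n!=1$, the shrinker identities of \cite[Section 2.3]{HZ26} read $u=f-n-W$, so this is the usual entropy.

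\subsection{Quoted results}
We use two $L^2$ theorems, valid for a line bundle $L$ on a Stein manifold $U$.

\smallskip\noindent\textbf{(H)} \cite[Chapter VIII, Section 6]{Dem}. Suppose $L$ has a smooth metric whose curvature is a K\"ahler form, not necessarily complete. Then every $\pp$-closed $L$-valued $(n,1)$-form $\beta$ in $L^2$ equals $\pp g$ for some $g$ with $\|g\|\le\|\beta\|$, the norms being taken with respect to this K\"ahler form.

\smallskip\noindent\textbf{(OT)} \cite{GZ15}. Let $\mathbb D$ be a disc with center $z_0$, and give the pullback of $L$ to $U\times\mathbb D$ a metric with locally bounded psh weights. Then every $L^2$ holomorphic section $s$ of $K_U+L$ over $U\times\{z_0\}$ extends to a holomorphic family $(s_z)$ with $|\mathbb D|^{-1}\int_{\mathbb D}\|s_z\|_z^2\le\|s\|_{z_0}^2$.

\smallskip
Next let $Z$ be a $d$-dimensional affine klt variety with a good torus action, meaning an effective action for which one point, the vertex, lies in every orbit closure. The local volume $\hvol(Z)$ is the infimum of $A_Z(v)^d\vol(v)$ over valuations centered at the vertex.

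\smallskip\noindent\textbf{(LX)} \cite[Sections 2 and 4]{LX20}. The infimum may be taken over torus-invariant Koll\'ar components. For such a $v$, the extended Rees algebra is finitely generated. Its spectrum $\cC\to\C$ has klt central fiber $\cC_0=\Spec\gr_v\cO(Z)$, and $(\cC,\cC_0)$ is plt.

\smallskip\noindent\textbf{(XZ)} \cite[Theorem 1.4]{XZ24}. Fix $d$ and $\epsilon,\theta>0$. Consider pairs $(Z,\zeta)$, with $\zeta$ a Reeb vector, such that
\[
\hvol(Z)\ge\epsilon,\qquad\hvol(Z)\ge\theta A_Z(\wt_\zeta)^d\vol(\wt_\zeta).
\]
There are finitely many $\mathbb Q$-Gorenstein flat families of klt singularities over bases of finite type, with fiberwise good actions of tori $T_j$, such that every such $(Z,\zeta)$ is isomorphic to a fiber, with $\zeta$ in the real span of the cocharacter lattice of $T_j$.

\section{Bergman kernels on a singular shrinker}\label{s:bergman}

In this section and the next we fix a singular shrinker, and $m$ ranges over multiples of $r$. We write $|s|$ for the pointwise norm defined by $e^{-m\varphi}$, and $\|s\|^2=\int|s|^2d\nu$. For $s\in R_{m,\lambda}$ and $x\in X^{\reg}$,
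\begin{equation}\label{e:flow}
|s|^2(\gamma_\tau x)=|s|^2(x)\exp\Big(\lambda\tau-m\int_0^\tau u(\gamma_\sigma x)\,d\sigma\Big),\qquad
\frac d{d\tau}u(\gamma_\tau x)=|\nabla^{1,0}u|^2(\gamma_\tau x).
\end{equation}

Call $c>0$ \emph{large} if $u<c$ on $\pi^{-1}(o)$. In that case every regular point with $u>c$ is uniquely of the form $\gamma_\tau x_0$ with $\tau>0$ and $u(x_0)=c$. Taking also $c\ge\lambda/m$, we see from \eqref{e:flow} that homogeneous sections of positive degree are bounded. Since $\gamma_\tau^*\nu\le e^{-c\tau}\nu$ on $\{u\ge c\}$, the measure $\nu$ is finite.

The nonvanishing loci $U$ of homogeneous sections of positive degree vanishing on $X\setminus X^{\reg}$ are smooth, affine and $\T$-invariant, and they cover $X^{\reg}$. We apply (H) and (OT) on such a $U$, with $L=-(m+1)K_U$. Holomorphic $L^2$ sections on $U$ extend to $X^{\reg}$. So for $m>0$ they form the Hilbert sum of the $R_{m,\lambda}$. From now on the homogeneous bases $(s_i)$ are orthonormal.

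\begin{lemma}\label{l:point}
Let $B_m=m^{-n}\sum_i|s_i|^2$.
\begin{enumerate}
\item $B_m$ is bounded on compact subsets of $X^{\reg}$, uniformly in $m$, and $\liminf B_m\ge e^u$.
\item For $x\in X^{\reg}$ and $\epsilon>0$, the sum of $|s_i(x)|^2$ over those $i$ with $|\lambda_i/m-u(x)|>\epsilon$ decays exponentially in $m$.
\end{enumerate}
\end{lemma}

\begin{proof}
The upper bound in (1) is the mean value inequality on balls of radius $m^{-1/2}$.

The lower bound is Tian's peak section construction \cite{Tia90}. Choose coordinates and a frame at $x$ with $\varphi=|z|^2+O(|z|^3)$. Cut off the $m$-th power of the frame at $|z|\approx m^{-2/5}$. By \eqref{e:nu}, the resulting section has squared norm $(1+o(1))m^{-n}e^{-u(x)}$. Its $\pp$ has norm $O(m^{-k})$ for all $k$. Correct it using (H). The correction is holomorphic on a ball of radius comparable to $m^{-2/5}$, so it is negligible at $x$.

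For (2), equation \eqref{e:flow} and part (1) give, for $|\tau|\le1$,
\[
\sum_ie^{\lambda_i\tau}|s_i(x)|^2\le Cm^ne^{m(\tau u(x)+C\tau^2)}.
\]
Take $\tau$ small, of either sign.
\end{proof}

We next show that no mass is lost at the singular set or at infinity.

\begin{prop}\label{p:equi}
Let $b_m=m^{-n}\sum_ie^{-\lambda_i/m}|s_i|^2$. Then $\liminf b_m\ge1$ pointwise and $b_m\to1$ in $L^1(\nu)$. Moreover $\DHm=u_*(e^u\nu)$. In particular $\W=\nu(X)$ and $u\in L^2(\nu)$.
\end{prop}

\begin{proof}
We first claim that, for large $c$,
\begin{equation}\label{e:mass}
\DHm((-\infty,c))\le\int_{\{u\le c\}}e^u\,d\nu .
\end{equation}
The weight of $\gamma_\tau^*\nu$ is $\varphi^\tau=\varphi+\int_0^\tau u\circ\gamma_\sigma\,d\sigma$. By Kiselman's minimum principle \cite{Kis78},
\[
\varphi_c=\inf_{\tau<0}(\varphi^\tau-c\tau)
\]
is psh. It equals $\varphi$ on $\{u\le c\}$. At $\gamma_\tau x_0$, with $u(x_0)=c$ and $\tau>0$, it equals $\varphi-\int_0^\tau(u(\gamma_\sigma x_0)-c)\,d\sigma$. Hence $\varphi_c$ is locally bounded on $X$ and locally $C^{1,1}$ on $X^{\reg}$. On $\{u>c\}$ it is harmonic along the complex orbits of $\xi$. Therefore $(\ddb\varphi_c)^n=\mathbf 1_{\{u\le c\}}\omega^n$.

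Take $c'<c$, still large and not an atom of $\DHm$. For $k$ sufficiently divisible, the linear system $R_{k,\le c'}$ is free and defines a birational map onto its image. Let $\varphi'=\varphi+\frac1k\log\sum_{\lambda_i\le c'k}|s_i|^2$ be the associated Fubini--Study weight. By \eqref{e:flow},
\[
(\varphi'-\varphi_c)(\gamma_\tau x_0)\le C-(c-c')\tau .
\]
Since $u$ is proper, $\varphi'-\varphi_c\to-\infty$ at infinity. Apply the Bedford--Taylor comparison principle, on a resolution, to the relatively compact sets $\{\varphi_c<\varphi'+j\}$, and let $j\to\infty$. This gives
\[
\int_X(\ddb\varphi')^n\le\int_{\{u\le c\}}\omega^n.
\]
The left side is $(2\pi/k)^n$ times the degree of the image. By Fujita approximation for graded linear series \cite[Theorem 3.5]{LM09}, it tends to $(2\pi)^nn!\,\DHm((-\infty,c'])$ as $k\to\infty$. Letting $c'\to c$ proves \eqref{e:mass}.

Now let $c$ be large and not an atom of $\DHm$ or of $u_*\nu$. Put $B_{m,c}=m^{-n}\sum_{\lambda_i\le cm}|s_i|^2$. Lemma \ref{l:point} gives $\liminf B_{m,c}\ge e^u\mathbf 1_{\{u<c\}}$, while \eqref{e:mass} gives the reverse inequality for the integrals. Hence $B_{m,c}\to e^u\mathbf 1_{\{u<c\}}$ in $L^1(\nu)$. By Lemma \ref{l:point}(2) and uniform integrability, for every bounded continuous $F$ on $[-b,\infty)$,
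\[
m^{-n}\sum_{\lambda_i\le cm}F(\lambda_i/m)|s_i|^2\longrightarrow F(u)e^u\mathbf 1_{\{u<c\}}\quad\text{in }L^1(\nu).
\]
Integrating identifies $\DHm$. Taking $F(\lambda)=e^{-\lambda}$ and bounding the tail by \eqref{e:DH} gives $b_m\to1$. The pointwise bound on $b_m$ is immediate from Lemma \ref{l:point}.
\end{proof}

We write $\E g=\W^{-1}\int g\,d\nu$, and $\Div$ for the divergence with respect to $\nu$. We shall use the following fact. If a real vector field $V$ on $X^{\reg}$ is complete, and a smooth top form $\beta$ and $\mathcal L_V\beta$ are integrable, then
\begin{equation}\label{e:div}
\int\mathcal L_V\beta=0 .
\end{equation}
Indeed, the time-one flow changes $\beta$ by $\int_0^1\exp(\sigma V)^*\mathcal L_V\beta\,d\sigma$ and preserves $\int\beta$. Taking $V=\frac12\nabla f$ and $\beta=\nu$ gives $\E u=0$. By Proposition \ref{p:equi}, this is \eqref{e:bary}.

\section{K-polystability}\label{s:poly}

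Fix a $\T$-invariant prime divisor $E$ over $X$. Put $w=\ord_E$ and $A=A_X(E)$. Choose the orthonormal bases $(s_i)$ adapted to $w$, and let $a_i=w(s_i)$. The main result of this section is the following.

\begin{theorem}\label{t:val}
We have $S(w)\le A$. If equality holds, then the filtration of $\bigoplus_{r\mid m}R_m$ defined by $w$ is split by a grading of this ring which refines the grading by $(m,\lambda)$.
\end{theorem}

\subsection{The ray attached to a divisor}
For $x\in X^{\reg}$ and $t>0$, let $\psi^{(k)}_t(x)$ be the upper semicontinuous regularization, in $(x,t)$, of
\[
\max\Big(0,\ \sup\Big\{\frac{\log|s|^2(x)+t\,w(s)}m:\ m\ge k,\ s\in R_m\text{ homogeneous},\ \|s\|\le1\Big\}\Big).
\]
Let $\psi_t$ be the decreasing limit as $k\to\infty$. This is a version of the construction in \cite{PS07,RWN14}.

Combining \eqref{e:izumi}, Lemma \ref{l:point}(1), and \eqref{e:flow} with $\tau=C_0t$, we get
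\begin{equation}\label{e:psi}
0\le\psi_t(x)\le\int_0^{C_0t}\big(u(\gamma_\sigma x)+b\big)\,d\sigma .
\end{equation}
Thus $\varphi+\psi_{\Re z}$ is locally bounded, $\T$-invariant and psh on $X^{\reg}\times\{\Re z>0\}$. In particular $\psi_t$ is convex in $t$, and it extends continuously by $\psi_0=0$. Its initial velocity $\rho=\lim_{t\downarrow0}\psi_t/t$ satisfies
\begin{equation}\label{e:rho}
0\le\rho\le C_0(u+b),\qquad t\rho\le\psi_t .
\end{equation}
By Proposition \ref{p:equi}, $\rho\in L^2(\nu)$.

\begin{lemma}\label{l:conv}
Suppose $m>0$ or $(m,\lambda)=(0,0)$, and let $p\ge0$. Let $s\in R_{m,\lambda}$ be a unit vector orthogonal to $\{s'\in R_{m,\lambda}:w(s')>p\}$. Then
\begin{equation}\label{e:conv}
\int|s|^2e^{-(m+1)\psi_t}\,d\nu\ge e^{-t(p+A)},\qquad(m+1)\int\rho\,|s|^2\,d\nu\le p+A .
\end{equation}
In particular $\E e^{-\psi_t}\ge e^{-tA}$ and $\E\rho\le A$.
\end{lemma}

\begin{proof}
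On $R_{m,\lambda}$ put $\|s'\|_t^2=\int|s'|^2e^{-(m+1)\psi_t}d\nu$. Let $\ell$ be the functional given by the $L^2(\nu)$ product with $s$, and let $N(t)=\log\|\ell\|_t^2$, using the dual norm. Then $N$ is continuous and $N(0)=0$.

We show that $N$ is convex. This is Berndtsson's theorem \cite{Bern09}, and we follow its proof by optimal extension \cite{GZ15}. Given $t_0>0$, choose $s'$ with $\|s'\|_{t_0}=1$ and $|\ell(s')|=\|\ell\|_{t_0}$. Extend $s'$ by (OT) over a small disc centered at $t_0$, and take the component of weight $\lambda$. This does not increase norms, and it gives a holomorphic family $s'_z\in R_{m,\lambda}$. Writing $\operatorname{av}$ for the average over the disc, Jensen's inequality gives
\[
N(t_0)\le\operatorname{av}\log|\ell(s'_z)|^2\le\operatorname{av}N(\Re z)+\log\operatorname{av}\|s'_z\|^2_{\Re z}\le\operatorname{av}N(\Re z).
\]
So $N(\Re z)$ is subharmonic, and $N$ is convex.

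Next take a unit polydisc with coordinates $(y_1,y')$ around a general point of $E$ on a resolution. We may assume that $E=\{y_1=0\}$, and that the complement of $E$ in a slightly larger polydisc embeds in $X^{\reg}$. There $\nu$ is comparable to $|y_1|^{2A-2}$ times Lebesgue measure. Apply Lemma \ref{l:point}(1) on the distinguished boundary, followed by the Schwarz lemma. This shows that every homogeneous $g$ of degree $m'>0$ with $\|g\|\le1$ satisfies $|g|^2\le C^{m'}|y_1|^{2w(g)}$. Hence $\psi_t\le C$ on $\{0<|y_1|^2<e^{-t}\}$, uniformly in $t$.

Expand $s'\in R_{m,\lambda}$ as $\sum_ky_1^kg_k(y')$ and integrate over this region. With constants independent of $t$ and $s'$, we get
\[
\|s'\|_t^2\ge c\,e^{-t(p+A)}\sum_{k\le p}\|g_k\|_{L^2}^2\ge c'e^{-t(p+A)}|\ell(s')|^2 .
\]
The last step holds because the sum vanishes only when $w(s')>p$, and then $\ell(s')=0$. Thus $N(t)\le t(p+A)+C$, and convexity improves this to $N(t)\le t(p+A)$.

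Since $1=\ell(s)\le\|\ell\|_t\|s\|_t$, the first inequality in \eqref{e:conv} follows. It remains true with $t\rho$ in place of $\psi_t$. Differentiating at $t=0$, by monotone convergence, gives the second. The last assertion is the case $m=p=0$.
\end{proof}

\begin{prop}\label{p:ineq}
We have $S(w)\le\E\rho\le A$.
\end{prop}

\begin{proof}
Fix $x\in X^{\reg}$ and $\epsilon>0$, and choose $t$ with $\psi_t(x)<t(\rho(x)+\epsilon/2)$. For large $m$, the definition of $\psi$ gives
\[
|s_i(x)|^2\le e^{-mt\epsilon/2}\quad\text{whenever }a_i\ge m(\rho(x)+\epsilon).
\]
For fixed $c$, put $h_m=m^{-n-1}\sum_{\lambda_i\le cm}a_ie^{-\lambda_i/m}|s_i|^2$. By \eqref{e:DH} and the above estimate, $(h_m-\rho b_m)_+\to0$ pointwise. By \eqref{e:izumi}, $h_m\le C_0(c+b)b_m$. Since $b_m\to1$ in $L^1(\nu)$, it follows that $\limsup\int h_m\,d\nu\le\int\rho\,d\nu$. Now let $c\to\infty$.
\end{proof}

\subsection{A holomorphic vector field from the equality case}
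Assume from now on that $S(w)=A$. Then $\E\rho=A$, and we put $\tilde\rho=\rho-A$.

\begin{lemma}\label{l:second}
The distribution $\pp\rho$ lies in $L^2(\nu)$, and $\E|\pp\rho|^2\le\E\tilde\rho^2$.
\end{lemma}

\begin{proof}
Let $q_t=\psi_t-t\rho\ge0$. Lemma \ref{l:conv} says that $\E(e^{-t\tilde\rho}e^{-q_t})\ge1$. Since $\tilde\rho$ is bounded below, square integrable and of mean zero,
\[
\E\big(e^{-t\tilde\rho}(1-e^{-q_t})\big)\le\E e^{-t\tilde\rho}-1=\tfrac12t^2\,\E\tilde\rho^2+o(t^2).
\]
Let $\chi\in C_c^\infty(X^{\reg})$ with $0\le\chi\le1$. On its support $q_t=O(t)$ uniformly, by \eqref{e:psi}. Hence
\begin{equation}\label{e:up}
\limsup_{t\downarrow0}\,t^{-2}\E(\chi q_t)\le\tfrac12\E\tilde\rho^2 .
\end{equation}

Let $Z$ be a smooth compactly supported $(1,0)$-vector field on $X^{\reg}$, and take $\chi=1$ on its support. Evaluating the Levi form of $\varphi+\psi_{\Re z}$ on $2\partial_z+Z$ gives, in the sense of distributions,
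\[
\ddot\psi+2\Re Z\dot\psi+|Z|^2+\psi_{i\bar j}Z^i\overline{Z^j}\ge0 .
\]
Pair this with $\chi\nu$ and move the spatial derivatives off $\psi$. We obtain $G''+H'+K\ge0$ on $(0,\infty)$, where
\[
G(t)=\E(\chi\psi_t),\qquad H(t)=-2\E(\psi_t\Re\Div Z),\qquad K(t)=\E|Z|^2+O(t).
\]
Here $G$ is convex with $G'(0+)=\E(\chi\rho)$, and $H(t)=-2t\,\E(\rho\Re\Div Z)+o(t)$. Integrating twice from $0$ gives
\[
\E(\chi q_t)\ge t^2\,\E(\rho\Re\Div Z)-\tfrac12t^2\,\E|Z|^2+o(t^2).
\]
Together with \eqref{e:up}, this shows $2\E(\rho\Re\Div Z)-\E|Z|^2\le\E\tilde\rho^2$ for all $Z$. The lemma follows from the Riesz representation theorem, as $\rho$ is real.
\end{proof}

\begin{prop}\label{p:holo}
The function $\rho$ is smooth on $X^{\reg}$. The vector field $V=\nabla^{1,0}\rho$ is holomorphic, and $\Div V=-\tilde\rho$.
\end{prop}

\begin{proof}
Let $g$ be a complex-valued $\T$-invariant function with $g,\pp g\in L^2(\nu)$. Solve $\pp g'=\pp g$ by (H) and average over $\T$. Then $g-g'\in R_{0,0}=\C$, so
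\begin{equation}\label{e:poinc}
\E|g-\E g|^2\le\E|\pp g|^2 .
\end{equation}
By Lemma \ref{l:second}, $\rho$ is a null vector of the nonnegative Hermitian form given by the difference of the two sides. It therefore lies in the kernel of this form. Testing against $\T$-averages of test functions gives $\Div V=-\tilde\rho$ weakly. Elliptic regularity shows that $\rho$ is smooth.

On an incomplete space we cannot simply integrate the Bochner formula, so we vary the metric instead. Let $\chi\in C_c^\infty(X^{\reg})$ be real and $\T$-invariant. For small $|\epsilon|$, the proof of \eqref{e:poinc} applies to the weight $\varphi+\epsilon\chi$. So
\[
Q(\epsilon)=\int\big(|\pp\rho|^2_{\omega+\epsilon\ddb\chi}-\tilde\rho^2\big)e^{-\epsilon\chi}d\nu
+\frac{(\int\tilde\rho\,e^{-\epsilon\chi}d\nu)^2}{\int e^{-\epsilon\chi}d\nu}\ge0 .
\]
As $Q(0)=0$, we get
\[
0=Q'(0)=\int\big(-\chi_{i\bar j}V^i\overline{V^j}-\chi|V|^2+\chi\tilde\rho^2\big)d\nu .
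\]
In local coordinates,
\[
e^{\varphi}\partial_i\partial_{\bar j}\big(V^i\overline{V^j}e^{-\varphi}\big)
=|\Div V|^2+2\Re\overline V(\Div V)+|V|^2+\partial_{\bar j}V^i\,\overline{\partial_{\bar i}V^j}.
\]
The last term equals $|\pp V|^2$, because $\nabla_{\bar j}\nabla_{\bar k}\rho$ is symmetric. Also $\overline V(\Div V)=-|V|^2$. So the right side is $\tilde\rho^2-|V|^2+|\pp V|^2$. Integrating by parts twice, we find $Q'(0)=-\int\chi|\pp V|^2d\nu$. Since $|\pp V|^2$ is $\T$-invariant and $\chi$ is arbitrary, $\pp V=0$.
\end{proof}

\subsection{Splitting the filtration}
Since $V$ is $\T$-invariant, $\mathcal L_V$ is a derivation of $R$ preserving each $R_{m,\lambda}$. It exponentiates to automorphisms of $X=\Proj R$, so the real and imaginary parts of $V$ are complete on $X^{\reg}$. Let $D$ be the derivation which equals $\mathcal L_V+mA$ on $R_m$. For $s,s'\in R_{m,\lambda}$ with $m>0$,
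\[
\mathcal L_V\big(\langle s,s'\rangle\nu\big)=\big(\langle\mathcal L_Vs,s'\rangle-(m+1)\tilde\rho\,\langle s,s'\rangle\big)\nu .
\]
All terms are integrable, so \eqref{e:div} gives
\begin{equation}\label{e:toep}
\langle Ds,s'\rangle_{L^2}=\int\big((m+1)\rho-A\big)\langle s,s'\rangle\,d\nu .
\end{equation}
Thus $D$ is self-adjoint on $R_{m,\lambda}$, and Lemma \ref{l:conv} becomes
\begin{equation}\label{e:key}
\|s\|=1,\quad s\perp\{w>p\}\quad\Longrightarrow\quad\langle Ds,s\rangle_{L^2}\le p .
\end{equation}

\begin{proof}[Proof of Theorem \ref{t:val}]
The inequality is Proposition \ref{p:ineq}. In the equality case we show that $Ds_i=a_is_i$ for all $i$.

For $m>0$, define
\[
e_{m,\lambda}=\sum_{\lambda_i=\lambda}\big(a_i-\langle Ds_i,s_i\rangle_{L^2}\big).
\]
Each summand is nonnegative by \eqref{e:key}. By \eqref{e:toep}, Proposition \ref{p:equi} and Fatou's lemma,
\begin{equation}\label{e:small}
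\limsup_{m\to\infty}m^{-n-1}\sum_\lambda e_{m,\lambda}e^{-\lambda/m}\le\W\big(S(w)-\E\rho\big)=0 .
\end{equation}

For homogeneous $s$ of positive degree, let $d(s)$ be the largest eigenvalue of $D$ occurring in $s$. Since $D$ is a derivation, $d(ss')\le d(s)+d(s')$. Choose a basis $(g_j)$ of $R_{m,\lambda}$ adapted to both filtrations $\{w\ge p\}$ and $\{d\le p\}$. Then
\[
e_{m,\lambda}=\sum_j\big(w(g_j)-d(g_j)\big).
\]
These summands are nonnegative too. Indeed, suppose $p=w(g_j)<d(g_j)$. Then $g_j$ is not in $\{w>p\}+\{d\le p\}$, so some unit vector is orthogonal to both spaces. That vector contradicts \eqref{e:key}.

Suppose now that $e_{m_0,\lambda_0}>0$. Then some $g\in R_{m_0,\lambda_0}$ has $w(g)-d(g)=\epsilon>0$. Put $m=km_0$. The subspace
\[
g^kR_{m,\lambda}\subset R_{2m,\lambda+k\lambda_0}
\]
is spanned by the vectors $g^kg_j$, each of which has $w-d\ge k\epsilon$. Expand such a vector in a doubly adapted basis of $R_{2m,\lambda+k\lambda_0}$. Only basis vectors with $w-d\ge k\epsilon$ can occur. Hence
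\[
e_{2m,\lambda+k\lambda_0}\ge k\epsilon\dim R_{m,\lambda}\qquad\text{for all }\lambda.
\]
Summing over $\lambda$ contradicts \eqref{e:small} as $k\to\infty$.

So every $e_{m,\lambda}$ vanishes. The second expression for $e_{m,\lambda}$ shows that the eigenvalues of $D$ are the $a_i$, with multiplicity. The first shows that the diagonal entries of $D$ in the basis $(s_i)$ are also the $a_i$. Comparing Hilbert--Schmidt norms, the off-diagonal entries vanish.

The eigenspaces of $D$ therefore split the filtration in every positive degree. Multiplication by one eigenvector gives the same conclusion in degree zero. Since $D$ is a derivation, its eigenspaces form a grading.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
The formula for the weighted volume is in Proposition \ref{p:equi}.

Apply Lemma \ref{l:tc} and Theorem \ref{t:val} to the product configurations of integral Reeb vectors. By continuity, the linear function $\eta\mapsto D_\eta\W(\xi)$ is nonnegative on the Reeb cone of $\T$. It vanishes at the interior point $\xi$, by \eqref{e:bary}. So it vanishes identically, and twisting does not change Futaki invariants.

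Lemma \ref{l:tc} and Theorem \ref{t:val} now give $\Fut(\cX)\ge0$ for every special test configuration. If $\Fut(\cX)=0$, then $p$ is split by a grading. Its Rees algebra is then a polynomial ring in one variable over a Veronese subring of $R$, so $\cX$ is a product.
\end{proof}

\section{Boundedness}\label{s:bdd}

Until the last subsection, $(\pi\colon X\to Y,\xi)$ is a K-semistable polarized Fano fibration. No metric is assumed.

\subsection{An estimate for valuations}
The next lemma is a weighted, noncompact form of the bound $\alpha\ge1/(n+1)$ of Fujita--Odaka \cite{FO18}.

\begin{lemma}\label{l:alpha}
Every homogeneous $s\in R_{m,\lambda}$ satisfies $\lambda\ge-nm$. For $v$ as in \eqref{e:izumi},
\[
v(s)\le S(v)\big(\lambda+(2n+1)m\big).
\]
\end{lemma}

\begin{proof}
First let $m>0$. Passing to a power, we may assume that $m$ is sufficiently divisible. Put $x=\lambda/m$, fix $\theta\in(0,1)$, and let $k=\lceil\theta M/m\rceil$, with $M\to\infty$ through multiples of $m$.

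Count a vector of weight $\lambda'$ in $R_M$ with mass $M^{-n}e^{-\lambda'/M}$. The total mass of a homogeneous basis of the subspace $s^kR_{M-km}$ tends to
\[
e^{-\theta x}(1-\theta)^n\int e^{-(1-\theta)\lambda'}d\DHm(\lambda')\ \ge\ e^{-\theta x}(1-\theta)^n\,\W .
\]
Here we used $e^{\theta\lambda'}\ge1+\theta\lambda'$ and \eqref{e:bary}. The mass of $R_M$ tends to $\W$. So $e^{-\theta x}(1-\theta)^n\le1$, and letting $\theta\to0$ gives $x\ge-n$.

On the same subspace $v\ge\theta Mv(s)/m$. The layer-cake formula and Fatou's lemma give
\[
S(v)\ge\frac{v(s)}m\,I,\qquad I=\int_0^1e^{-\theta x}(1-\theta)^n\,d\theta .
\]
Integrating the derivative of $e^{-\theta x}(1-\theta)^{n+1}$ over $[0,1]$ yields
\[
1\le\big(n+1+\max(x,0)\big)I\le(x+2n+1)I .
\]
This proves the lemma for $m>0$. For $m=0$, apply it to $s^ks_0$, with $s_0$ homogeneous of positive degree, and let $k\to\infty$.
\end{proof}

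\subsection{The local volume of the anticanonical cone}
Let $\widehat X=\Spec R$, of dimension $n+1$, and let $\xi_0$ generate the $\C^*$-action given by the degree $m$.

The variety $\Spec_X\bigoplus_{m\geq 0}\cO_X(-mK_X)$ maps properly and birationally to $\widehat X$. Locally it is the quotient of $\widetilde X\times\C$ by a cyclic group acting freely in codimension one, where $\widetilde X$ is an index-one cover. So it is klt. Over $X^{\reg}$ it is the total space of $K_X$, and its tautological $(n+1)$-form $\Omega$ vanishes nowhere. Hence $\widehat X$ is klt and $\Omega$ trivializes its canonical sheaf.

The form $\Omega$ is $\T$-invariant and has $\xi_0$-weight one. For any torus acting on $\widehat X$, write $a(\eta)$ for the $\eta$-weight of $\Omega$. If $\eta\ne0$ lies in the closed Reeb cone, then $a(\eta)=A_{\widehat X}(\wt_\eta)>0$.

Choose $\beta\in(2n+1,2n+2)$ so that $\zeta=\xi+\beta\xi_0$ generates a dense subgroup of $\T\times S^1$. This excludes only countably many values of $\beta$. By Lemma \ref{l:alpha}, $\zeta$ is a Reeb vector on $\widehat X$. It has weight $\lambda+\beta m$ on $R_{m,\lambda}$, and $a(\zeta)=\beta$.

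\begin{lemma}\label{l:kollar}
If $v$ is a $\T\times\C^*$-invariant Koll\'ar component over the vertex of $\widehat X$, then $S(v)\le A_{\widehat X}(v)$.
\end{lemma}

\begin{proof}
Let $\cR=\bigoplus_{k\in\mathbb Z}t^{-k}\{v\ge k\}$, $\cC=\Spec\cR$ and $A=A_{\widehat X}(v)$. Using the grading by $m$, put $\cX=\Proj\cR$ and $\cY=\Spec\cR_0$. We check that this is a special test configuration.

The grading $\C^*$ acts freely in codimension one on the complement $\cC^\circ$ of the irrelevant locus. Over $t\ne0$ this is clear. At the generic point of $\cC_0$ it holds because $\gr_vR$ is nonzero in all large degrees.

The form $t^{-A}\Omega\wedge dt$ trivializes $K_\cC$ and has degree one. Contracting it with the Euler field identifies $\cO_\cX(m)$ with $\cO_\cX(-mK_{\cX/\C})$. Local slices of $\cC^\circ\to\cX$ are quasi-\'etale over $\cX$. So by (LX), $(\cX,X_0)$ is plt, where $X_0=\Proj\gr_vR$ is the reduced and irreducible central fiber. By adjunction, $X_0$ is klt and $-K_{X_0}$ is ample.

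The rings $\cR$ and $\gr_vR$ are normal. Hence $\cX\to\cY$ and $X_0\to Y_0=\Spec\gr_vR_0$ are contractions onto normal varieties. Finally, $\gr_vR_0$ has the same weight multiplicities as $R_0$, so $\xi$ is a Reeb vector on $Y_0$.

Under the above identification, $p(s)=v(s)-mA$. Thus $0\le\Fut(\cX)=\W(A-S(v))$.
\end{proof}

\begin{prop}\label{p:cone}
We have
\[
\hvol(\widehat X)\ge\vol(\wt_\zeta)\ge\frac{n!\,e^{-n}}{(n+2)^{n+1}}\,\W .
\]
\end{prop}

\begin{proof}
Let $v$ and $A$ be as in Lemma \ref{l:kollar}. That lemma and Lemma \ref{l:alpha} give $v(s)\le A\wt_\zeta(s)$ for all homogeneous $s$. The ideal $\{v\ge k\}$ is spanned by homogeneous elements, so it lies in $\{\wt_\zeta\ge k/A\}$. Therefore $A^{n+1}\vol(v)\ge\vol(\wt_\zeta)$, and (LX) gives the first inequality.

Counting basis elements with $\lambda+\beta m<k$ by means of \eqref{e:DH}, and using Fatou's lemma, we get
\[
\vol(\wt_\zeta)\ge n!\int(\lambda+\beta)^{-n-1}\,d\DHm .
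\]
The measure $\DHm$ is supported in $[-n,\infty)$. On this interval $e^\lambda(\lambda+\beta)^{-n-1}$ is increasing, so it is at least $e^{-n}(n+2)^{-n-1}$. The second inequality follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
By Proposition \ref{p:cone}, the pairs $(\widehat X,\zeta)$ satisfy the hypotheses of (XZ), with $\theta=(2n+2)^{-n-1}$. So they are fibers of finitely many families with good actions of tori $T_j$. We may take the bases connected and affine, and we fix one family.

By flatness, the multiplicities of the $T_j$-weights are the same on all fibers, and hence so is the Reeb cone. The linear function $a$ is also constant in the family, since the family is $\mathbb Q$-Gorenstein. By the choice of $\beta$, the torus $T_j$ contains $\T\times S^1$.

We first recover the grading. The vector $\xi_0$ is a lattice point of the closed Reeb cone with $a(\xi_0)=1$. The function $a$ is positive on this cone away from the origin, so its slice $\{a=1\}$ is compact. Hence there are finitely many possibilities for $\xi_0$, and we fix one.

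Take the Proj of the coordinate ring of the family with respect to $\xi_0$, and the Spec of its degree-zero part. Both are flat over the base and commute with base change. This gives a family of finite type containing $X\to Y$ as a fiber.

It remains to recover $\xi$. The subtorus $T'\subset T_j$ fixing $\Omega$ acts effectively on $X$, contains $\T$, and acts on $R$ by the canonical lift. The function $\W$ on the Reeb cone of $T'$ depends only on the weight multiplicities, and hence only on $j$ and $\xi_0$. It is strictly convex, and $\xi$ is a critical point by K-semistability. So $\xi$ and $\W(\xi)$ are determined by $j$ and $\xi_0$.
\end{proof}

The proof also shows that $R$ has homogeneous generators whose bidegrees $(m,\lambda)$ lie in a finite set depending only on $n$ and $\epsilon$.

\subsection{Applications to shrinkers}
\begin{proof}[Proof of Theorem \ref{A}]
By \cite[Theorems A and B]{HZ26}, $X$ satisfies Definition \ref{def:shrinker}. Theorem \ref{B} gives (1), together with $\W=e^{n+W}\ge e^{n-\Lambda}$. Theorem \ref{C} then gives boundedness and the finiteness of the set of entropies. There are finitely many homeomorphism types by semialgebraic triviality \cite{Har80}. The Cartier index divides the least common multiple of the positive degrees of the generators of $R$.

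Let $x$ be a zero of $\xi$. Some generator $s$, of bidegree $(m,\lambda)$ with $m>0$, does not vanish at $x$. Replace $s$ by its $r$-th power. Then $\log|s|^2$ is bounded near $x$. Apply \eqref{e:flow} at regular points tending to $x$. We find that $|\lambda-mu(x)|\,\tau$ is bounded independently of $\tau>0$. Hence $u(x)=\lambda/m$, and $f(x)=\lambda/m+n+W$ lies in a finite set depending only on $n$ and $\Lambda$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{D}]
The first assertion of (1) is contained in Theorem \ref{A}. For a fixed compact flow on a finite time interval, Perelman's monotonicity bounds all pointed Nash entropies from below \cite[Section 5]{Bam20}. So all its tangent flows have $W\ge-\Lambda$ for a single $\Lambda$, and Theorem \ref{A} applies.

For (2), complete smooth shrinkers satisfy $W\ge-C_n$ by \cite{Zha26,GPSS22}. They are bounded, with finitely many entropies, by Theorems \ref{B} and \ref{C}. The smooth fibers of an algebraic family have finitely many diffeomorphism types by Nash triviality \cite{CS92}.
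\end{proof}

\end{document}
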